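\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rot}{rot}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\numberwithin{equation}{section}

\begin{document}

\title{Steady three-dimensional rotational flows: energy minimization need not produce a solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Steady ideal flows and magnetostatic equilibria are classically sought by minimizing energy among fields of prescribed topology. It is well known that the relaxed state may have tangential discontinuities. We show that it may fail to solve the equations at all. In every toroidal shell of revolution whose inner wall has a non-convex cross-section, we construct a smooth, nowhere vanishing field for which no weak limit of any minimizing sequence is a weak solution of the steady Euler equations. Arnold's variational problem then has no minimizer, even in the strong $L^2$ closure of the orbit, and the total current diverges along every minimizing sequence. The same holds for the variational principle with two stream functions and for the adiabatic principle of Kruskal and Kulsrud. For an explicit smooth flow in a thin shell we obtain a dichotomy: it is the unique global minimizer if the cross-section has positive curvature, and the failure above occurs if the curvature changes sign.
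\smallskip

\noindent{\em Mathematics subject classification (AMS, 2020):} 35Q31, 76B03, 76W05, 49J45.
\end{abstract}

\section{Introduction}

A steady flow of an ideal fluid in a bounded domain $\Omega\subset\RR^3$ satisfies
\[
(v\cdot\nabla)v=-\nabla p,\qquad \Div v=0,
\]
with $v$ tangent to $\partial\Omega$. If $v$ is read as a magnetic field, these are the equations of magnetostatics. We call a divergence-free field $v\in L^2(\Omega)$, tangent to the boundary, a \emph{weak solution} if
\begin{equation}\label{weak}
\int_\Omega \Sigma_\xi(v,v)=0,\qquad \Sigma_\xi(v,v):=v\cdot(v\cdot\nabla)\xi,
\end{equation}
for all divergence-free $\xi\in C_c^\infty(\Omega)$. This notion allows vortex sheets and much worse.

The classical route to large three-dimensional solutions is to deform a given field so as to lower its energy as far as possible \cite{KK,GR,Ar,Mof}. One expects the limit to be a solution, possibly with discontinuities. Buffoni and Wahl\'en \cite{BW} constructed flows $v=\nabla f\times\nabla g$ near a constant one as critical points of such a functional, and raised the question whether minimizing sequences converge to some kind of weak solution. The aim of this paper is to show that, in the large, they need not.

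Let $M$ be a compact annulus with smooth boundary in the half-plane $\{r>0\}$ of cylindrical coordinates, and let $\overline\Omega$ be the shell obtained by rotating it about the axis. The \emph{inner wall} is the boundary curve of $M$ that is enclosed by the other. We denote by $z\in\TT=\RR/\mathbb Z$ the angle of rotation divided by $2\pi$. Volume is normalized to total mass one, and $\nabla f\times\nabla g$ is the field with flux form $df\wedge dg$ for this volume; it is a constant multiple of the usual one.

The data are a smooth function $\psi\colon M\to[f_-,f_+]$ without critical points, equal to $f_\pm$ on the two walls, and a function $H\in C^\infty([f_-,f_+])$. They define the nowhere vanishing field $u=\nabla\psi\times\nabla z$. A pair $(f,g)$ is \emph{admissible} if
\begin{itemize}
\item $f\colon\overline\Omega\to[f_-,f_+]$ is smooth and $f=\psi$ on $\partial\Omega$,
\item $g-z$ is a smooth real-valued function on $\overline\Omega$.
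\end{itemize}
No symmetry is imposed on $(f,g)$. We write $v=\nabla f\times\nabla g$ and
\[
I(f,g)=\int_\Omega\Big\{\frac12|v|^2+H(f)\Big\}.
\]
Every diffeomorphism $\Phi$ of $\overline\Omega$ isotopic to the identity gives an admissible pair $(\psi,z)\circ\Phi^{-1}$, whose field is $u$ frozen into $\Phi$. We consider three problems.
\begin{description}
\item[(A)] Minimize $\int\frac12|v|^2$ over all volume-preserving $\Phi$. Here $v=\Phi_*u$. This is the problem of Arnold \cite{Ar} and Moffatt \cite{Mof}, and it does not involve $H$.
\item[(B)] Minimize $I$ over all admissible pairs. This is the functional of \cite{GR,BW}, with Bernoulli function $H$, for flows that are periodic along their stream lines.
\item[(C)] Given $\alpha>1$ and $P_0>\max H$, minimize
\[
\int\frac12|v|^2+\frac1{\alpha-1}\int(P_0-H(\psi))(\det D\Phi)^{1-\alpha}
\]
over all $\Phi$. This is the energy of an adiabatic plasma \cite{KK}.
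\end{description}

\begin{thm}\label{main}
Assume that the inner wall is not a convex curve. Then $\psi$ and $H$ can be chosen, with $u$ arbitrarily close in $L^2$ to a non-zero potential flow, so that the following holds for each of the problems (A), (B), (C) and for every minimizing sequence, with fields $v^n$.
\begin{itemize}
\item[(a)] No weak $L^2$ limit of a subsequence of $(v^n)$ is a weak solution.
\item[(b)] No subsequence of $(v^n)$ converges in measure. Consequently $\|\rot v^n\|_{L^1(\Omega)}\to\infty$.
\end{itemize}
In particular, the infimum in (A) is not attained in the strong $L^2$ closure of the orbit of $u$.
\end{thm}

\begin{rems}$ $
\begin{itemize}
\item By (b), the relaxed state cannot be described by current sheets of finite total strength.
\item The weak closure of the orbit is invariant under volume-preserving flows, so minimizing over it does give a weak solution. By (b), the energy of that solution is strictly below the infimum in (A).
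\item The theorem is about ground states. A relaxation process that preserves the topology may still converge to a solution, but only by stopping strictly above the infimum. We do not decide what happens for any particular evolution equation.
\item The proof uses the rotational symmetry of $\Omega$ and $u$. We do not know whether minimizers exist in generic domains.
\end{itemize}
\end{rems}

The second result shows that curvature is the deciding factor, and that the failure can occur when $u$ is itself a smooth solution with weak shear. Let $\Gamma$ be a smooth simple closed curve of length one in $\{r>0\}$, with curvature $\kappa$ measured towards its inside. Let $M$ be the annulus around $\Gamma$ defined in Section \ref{sec:thin}, whose width is $\delta/(2\pi r)$ to leading order. Put
\begin{equation}\label{thindata}
\eta=\delta^{1/2},\qquad H(f)=\tfrac12+\eta f,\qquad f_\pm=\pm\tfrac12+\tfrac\eta8,
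\end{equation}
with $f_+$ on the inner wall, and let $\psi$ minimize $I(\psi,z)$ among axisymmetric functions. Then $u$ is a smooth steady flow of Solov'ev type \cite{So}.

\begin{thm}\label{thin}
Let $\delta>0$ be sufficiently small, depending on $\Gamma$.
\begin{itemize}
\item[(i)] If $\kappa>0$ everywhere, there is $c=c(\Gamma,\delta)>0$ such that
\[
I(f,g)-I(\psi,z)\ge c\big(\|v-u\|_{L^2}^2+\|f-\psi\|_{L^2}^2\big)
\]
for all admissible pairs. Hence $u$ is the unique minimizing field in (A), (B) and (C), and all minimizing sequences converge to it strongly.
\item[(ii)] If $\kappa$ changes sign, no weak limit of a minimizing sequence in (A), (B) or (C) is a weak solution, and no such sequence converges strongly.
\end{itemize}
\end{thm}

The mechanism is the following. Fast stream lines lower the energy by taking the inside of each bend. Where the bend reverses, they have to pass the slow ones. This is impossible within a meridional plane, but possible in three dimensions, where the two families can use alternating layers in $z$. Thinner layers always cost less, so minimizing sequences refine without end. In the limit the two families cross at the same points, and their relative motion carries momentum that the mean field does not account for. The main work is to show that this missing stress is not absorbed by the pressure.

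The compression of the third variable in Section \ref{sec:min} is the device that Shnirelman \cite{Sh} used to show that shortest paths need not exist in the group of volume-preserving diffeomorphisms of a cube. The limiting objects are generalized flows in the sense of Brenier \cite{Br89}, which Buffoni \cite{Bu} adapted to steady problems. Part (i) of Theorem \ref{thin} uses Brenier's idea of certifying a minimizer through the action of its trajectories. The underlying instability is the centrifugal or ballooning one; displaced flux tubes of finite amplitude are studied formally in \cite{HCBW}. We also use the div--curl structure of \cite{Mu}.

Lower bounds for the energy in (A) are given in \cite{Ar,FH}; see \cite[Chapter III]{AK} for a survey. Two-dimensional minimizers with prescribed topology are studied in \cite{LS}. There are fields that are not equivalent to any smooth equilibrium \cite{CV,EP}, but these obstructions say nothing about weak solutions. Indeed, convex integration gives H\"older continuous solutions with prescribed topology \cite{EPP1}, with no claim of minimality. Relaxation equations are analyzed in \cite{Br14,BFV,CP}, where a central difficulty is to identify the weak limit as a solution. The recent counterexamples to Grad's conjecture \cite{GLT,La,EPP2} are smooth non-symmetric equilibria obtained by other methods. We know of no earlier example in which the weak limits of all minimizing sequences fail to satisfy \eqref{weak}.

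\section{Minimizing sequences}\label{sec:min}

We use coordinates $(x,y,z)\in\TT\times[-\frac12,\frac12]\times\TT$ in which $(x,y)$ parametrize $M$, the normalized volume is $dx\,dy\,dz$, and $\psi=f_\pm$ at $y=\pm\frac12$. They will be specified in each of the next two sections. The Euclidean metric is
\[
G=G_M+\rho^2dz^2,\qquad\rho=2\pi r,
\]
where $G_M$ is the metric of the half-plane. Its coefficients do not depend on $z$. We write $v=v_1\partial_x+v_2\partial_y+v_3\partial_z$, and $v'$ for the meridional part $v_1\partial_x+v_2\partial_y$. In these components, the divergence and $\nabla f\times\nabla g$ are given by their Cartesian formulas, while $|v|^2=G(v,v)$ and $\Sigma_\xi=\frac12\mathcal L_\xi G$. The $L^2$ norm is denoted by $\|\cdot\|$.

For an admissible pair and a continuous function $F$, the field $F(f)v$ is divergence free and tangent to the boundary. By Stokes' theorem,
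\begin{equation}\label{flux}
\iint F(f)\,v_1\,dy\,dz=\int_{f_-}^{f_+}F\qquad\text{for every }x .
\end{equation}
Let $I_A$ be the infimum of $I$ over the pairs allowed in (A).

\begin{prop}\label{general}
Every pair allowed in (A) satisfies
\begin{equation}\label{drop}
I_A\le I(f,g)-\tfrac12\|\rho v_3\|^2 .
\end{equation}
Every minimizing sequence for (A), (B) or (C) satisfies
\begin{equation}\label{three}
\limsup I(f^n,g^n)\le I_A,\qquad \|v_3^n\|\to0,\qquad \int\Sigma_\xi(v^n,v^n)\to0
\end{equation}
for all divergence-free $\xi\in C_c^\infty(\Omega)$.
\end{prop}

\begin{proof}
In each problem the functional equals $I+\mathcal D$ up to an additive constant. Here $\mathcal D=0$ in (A) and (B), while in (C), with $j=\det D\Phi$,
\[
\mathcal D=\int(P_0-H(\psi))\Big(\frac{j^{1-\alpha}-1}{\alpha-1}+j-1\Big)\ge0 .
\]
The pairs of (A) are allowed in all three problems and have $\mathcal D=0$. This gives the first assertion in \eqref{three}; in particular $(v^n)$ is bounded in $L^2$.

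For a positive integer $l$, put
\[
f_l(x,y,z)=f(x,y,lz),\qquad g_l(x,y,z)=l^{-1}g(x,y,lz).
\]
This pair is admissible, and its field is $(v_1,v_2,v_3/l)(x,y,lz)$. Suppose that $(f,g)$ comes from $\Phi$. Since $\psi$ does not depend on $z$, the pair $(f_l,g_l)$ comes from the lift of $\Phi$ through the covering $z\mapsto lz$. The lift is isotopic to the identity and has Jacobian $j(x,y,lz)$. Thus the operation preserves each of the three classes, leaves $\mathcal D$ unchanged, and lowers $I$ by $\frac12(1-l^{-2})\|\rho v_3\|^2$. This proves \eqref{drop} and the second assertion in \eqref{three}.

Finally, transporting a competitor by the time $t$ flow of $\xi$ changes the functional by $t\int\Sigma_\xi(v,v)+O(t^2\|v\|^2)$. Let $n\to\infty$ and then $t\to0^\pm$ to obtain the third assertion.
\end{proof}

By \eqref{three}, a strong limit of a minimizing sequence is a weak solution.

We shall use twice the following approximation property \cite{BG}. Every measure-preserving bijection of a square is a limit in measure of end points of smooth area-preserving isotopies, starting at the identity and supported in the open square. (One approximates by permutations of small squares, and exchanges adjacent squares by a half-turn.) We apply it to the $(y,z)$ cross-section.

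\section{Shells with a non-convex inner wall}\label{sec:shell}

Let $\bar v=\nabla\bar\psi\times\nabla z$ be a non-zero potential flow. Thus $\bar\psi$ solves $\Div(\rho^{-1}\nabla\bar\psi)=0$ in the planar domain $M$ and takes distinct constant values on the walls. By Hopf's lemma and an index count it has no critical points. We take action-angle coordinates $(x,y)$, so that
\[
\bar v=V(y)\,\partial_x,\qquad V>0 .
\]
The one-form dual to $\bar v$ is closed, hence equal to $W\,dx$ plus the differential of a function on $M$.

We shall add to $\bar v$ a small amount of fluid whose Bernoulli function is larger by a constant $h>0$. Its preferred path is determined by the weight
\[
m=\big(|\bar v|^2+2h\big)^{1/2}.
\]
Let $\ell$ be the minimum of the weighted length $\int m\,|dq|$ over closed curves $q$ in $M$ with $\oint dx=1$.

\begin{lem}\label{curve}
If $h$ is large, the minimum is attained by a unique curve $\gamma$. This curve is simple and $C^1$, it is smooth in the interior of $M$, and it is transversal to $\bar v$ at some interior point.
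\end{lem}

\begin{proof}
Minimizers exist and are simple. They are $C^{1,1}$, and smooth away from the walls \cite{ABB}. Their Euclidean lengths are bounded independently of $h\ge1$, and the first two derivatives of $\log m$ are $O(1/h)$. Let $\kappa_\nu$ be the component of the curvature along a unit normal $\nu$. On an arc that can be pushed in the direction $\nu$ within $M$, the first variation gives
\begin{equation}\label{push}
\kappa_\nu\le\partial_\nu\log m=O(1/h)\quad\text{almost everywhere.}
\end{equation}

Suppose that there are two minimizers. If they are disjoint, the outer one can be pushed inwards everywhere. Its total inward curvature is $2\pi$, which contradicts \eqref{push}. If they meet, an arc of each bounds a topological disc $\Delta\subset M$ with two corners, and both arcs can be pushed into $\Delta$. The exterior angles are at most $\pi$, so the total curvature of the two arcs towards $\Delta$ is non-negative. By \eqref{push}, their total absolute curvature is $O(1/h)$. They are therefore graphs $Y_1>Y_2$ of small slope over the chord joining the corners. Write the geodesic equation for graphs as $Y''=\mathcal F(t,Y,Y')$; the function $\mathcal F$ has Lipschitz constant $O(1/h)$ on bounded slopes. Inequality \eqref{push} says that $Y_1''\ge\mathcal F(t,Y_1,Y_1')$ and $Y_2''\le\mathcal F(t,Y_2,Y_2')$. Hence $w=Y_1-Y_2>0$ vanishes at the ends and satisfies
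\[
-w''\le Ch^{-1}(w+|w'|).
\]
Multiplying by $w$ and using Poincar\'e's inequality gives a contradiction for large $h$.

If $\gamma$ were nowhere transversal to $\bar v$ in the interior, it would be a stream line of $\bar v$. Since $\rot\bar v=0$, stream lines satisfy $\kappa_\nu=\partial_\nu\log|\bar v|$, and so $\partial_\nu\log m=\kappa_\nu|\bar v|^2/m^2$. As $|\bar v|<m$, inequality \eqref{push} forces $\kappa_\nu\le0$ wherever $\gamma$ can be pushed in the direction $\nu$. Every stream line other than the inner wall can be pushed inwards, and has points of positive inward curvature. The inner wall can be pushed outwards and, not being convex, has points of positive outward curvature. Both cases are impossible.
\end{proof}

We fix such an $h$ and parametrize $\gamma$ with speed $|\dot\gamma|=m$, calling its period $T$. Then
\begin{equation}\label{action}
\int_0^T\Big\{\frac12|\dot\gamma-\bar v(\gamma)|^2+h\Big\}\,dt=\ell-W .
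\end{equation}
We take $H=h\theta$, where $\theta\colon[f_-,f_+]\to[0,1]$ is smooth, and denote by $s=\int_{f_-}^{f_+}\theta$ the flux of the fast fluid. From now on $\theta$ also stands for $\theta(f)$. By \eqref{flux}, $\int v\cdot\bar v=W(f_+-f_-)$. Hence $I$ differs by a constant from
\[
K(f,g)=\int\Big\{\frac12|v-\bar v|^2+h\theta\Big\}.
\]

\begin{prop}\label{upper}
For every $\epsilon>0$ one can choose $\psi$ and $\theta$ such that $\|u-\bar v\|<\epsilon$, $0<s<\epsilon$, and the infimum of $K$ over the pairs allowed in (A) is at most $s(\ell-W+\epsilon)$.
\end{prop}

\begin{proof}
{\bf First step.} Approximate $x\mapsto\gamma(Tx)$ in $C^1$ by a smooth embedded curve in the interior of $M$. Choose a diffeomorphism of $M$, isotopic to the identity, that maps $(x,0)$ to this curve. Precompose it with a diffeomorphism in $y$ that sends most of $[-\frac12,\frac12]$ close to $0$. By \eqref{action}, we obtain a diffeomorphism $Y$ such that
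\[
\int_M\Big\{\frac12|T^{-1}\partial_xY-\bar v(Y)|^2+h\Big\}\,dx\,dy\le\frac{\ell-W+\epsilon/4}{T}.
\]
Let $Y_t$, $0\le t\le1$, be a smooth path that goes from the identity to $Y$ and returns the same way, and is constant near $t=0$ and $t=1$. If it stays at $Y$ for a large enough proportion of the time, the average over $t$ of the corresponding integral is at most $(\ell-W+\epsilon/2)/T$.

\noindent{\bf Second step.} Let $\tau>0$ be small. Consider the family equal to $Y_{z/\tau}$ for $0\le z\le\tau$ and to the identity for $\tau\le z\le1$. The images of $dx\,dy$ under this family have average density $1+O(\tau)$ in $C^\infty$. Moser's construction \cite{Mos} gives a diffeomorphism $X=\mathrm{id}+O(\tau)$ in $C^1$, isotopic to the identity, that carries this average density to $1$. Compose the family on the left with $X$ and call the result $X_z$. If $\varrho_z$ is the density of $(X_z)_*(dx\,dy)$, then $\int_0^1\varrho_z\,dz=1$. Therefore
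\[
\Psi(q,z)=\Big(X_z(q),\int_0^z\varrho_t(X_z(q))\,dt\Big),\qquad q\in M,
\]
is a volume-preserving diffeomorphism of $\overline\Omega$, isotopic to the identity.

Define $(\mathcal V,\Theta)=(1/T,1)$ for $0\le z<\tau$, and $(\mathcal V,\Theta)=(V(y),0)$ for $\tau\le z<1$. The meridional part of $\Psi_*(\mathcal V\partial_x)$ at $\Psi(q,z)$ is $\mathcal V\partial_xX_z(q)$. For $z\ge\tau$ it differs from $\bar v$ by $O(\tau)$. Consequently
\begin{equation}\label{comp}
\int\Big\{\frac12|\mathcal V\partial_xX_z-\bar v(X_z)|^2+h\Theta\Big\}\le\frac\tau T\Big(\ell-W+\frac\epsilon2\Big)+O(\tau^2).
\end{equation}
We fix $\tau$ so small that the last term is less than $\tau\epsilon/(4T)$.

\noindent{\bf Third step.} Consider the pair of functions of $y$ alone that equals $(1/T,1)$ on $[-\frac12,-\frac12+\tau)$ and, on the remaining interval, equals $(V,0)$ composed with the increasing affine map onto $[-\frac12,\frac12]$. A piecewise affine, measure-preserving bijection of the $(y,z)$ square carries it to $(\mathcal V,\Theta)$. Smooth its jump over a very short interval, obtaining $V_0(y)>0$ and $\Theta_0(y)\in[0,1]$. Set
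\[
\psi(y)=\int_0^yV_0,\qquad \theta(\psi(y))=\Theta_0(y).
\]
Then $u=V_0\partial_x$, and $s=\int\Theta_0V_0\,dy$ is as close to $\tau/T$ as we wish. Both $s$ and $\|u-\bar v\|$ are less than $\epsilon$ if $\tau$ was chosen small.

By the approximation property there is an area-preserving $\varphi$ of the cross-section such that $(V_0,\Theta_0)\circ\varphi^{-1}$ is as close to $(\mathcal V,\Theta)$ in $L^2$ as we wish. Take $\Phi(x,y,z)=\Psi(x,\varphi(y,z))$. For the corresponding pair, $K-\frac12\|\rho v_3\|^2$ is arbitrarily close to the left side of \eqref{comp}. Now apply \eqref{drop}.
\end{proof}

For each $\epsilon$ we fix these data. In the rest of the section, $o(\cdot)$ refers to $\epsilon\to0$ and is uniform in the pairs and sequences considered.

\begin{lem}\label{structure}
Admissible pairs with $K\le s(\ell-W+2\epsilon)$ satisfy
\begin{equation}\label{amb}
\int(1-\theta)|v-\bar v|^2+\int\theta\rho^2v_3^2=o(s).
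\end{equation}
Moreover, for every continuous $F$ on $M\times\RR^2$ with $|F(q,a)|\le C(1+|a|^2)$,
\begin{equation}\label{fast}
\int\theta\,F(q,v')=s\int_0^TF(\gamma,\dot\gamma)\,dt+o(s).
\end{equation}
\end{lem}

\begin{proof}
Let $\mu$ be the image of the measure $s^{-1}\theta\,dx\,dy\,dz$ under the map $(q,z)\mapsto(q,v'(q,z))$. Since $\theta v$ is divergence free with flux $s$,
\begin{equation}\label{closed}
\int d\phi(a)\,d\mu=0\quad(\phi\in C^1(M)),\qquad\int dx(a)\,d\mu=1 .
\end{equation}
In particular $\int\theta v\cdot\bar v=sW$, and so
\begin{equation}\label{split}
K+sW=\frac12\int(1-\theta)|v-\bar v|^2+\frac12\int\theta\rho^2v_3^2+s\mathcal A(\mu),
\end{equation}
where $\mathcal A(\mu)=\frac12\int(|a|^2+m^2)\,d\mu$.

Let $\mu$ now be any non-negative measure with \eqref{closed} and $\mathcal A(\mu)<\infty$. Its first moment in $a$ is a divergence-free vector measure $\mathbf j$ in the plane, supported in $M$. It is the rotated gradient of a function $S\in BV(\RR^2)$ which, after a choice of sign, is $0$ outside the outer wall and $1$ inside the inner wall. For almost every $t\in(0,1)$, the boundary of $\{S>t\}$ is a sum of simple closed curves in $M$ \cite[4.2.25]{Fe}, at least one of which surrounds the hole. By the coarea formula,
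\[
\mathcal A(\mu)\ge\int m|a|\,d\mu\ge\int m\,d|\mathbf j|\ge\ell .
\]
If equality holds throughout, Lemma \ref{curve} shows that $\mathbf j$ is the unit tangent measure of $\gamma$. Furthermore, $\mu$-almost everywhere, $a$ points along $\mathbf j$ and $|a|=m$. Thus $\mu$ is the image $\mu_\gamma$ of $dt$ under $(\gamma,\dot\gamma)$.

Now \eqref{split} gives \eqref{amb}, together with $\mathcal A(\mu)\le\ell+2\epsilon$. Along any sequence $\epsilon\to0$ the measures $\mu$ have bounded masses and second moments. Every weak limit satisfies \eqref{closed} and $\mathcal A\le\ell$, so it is $\mu_\gamma$. As $\mathcal A(\mu)\to\mathcal A(\mu_\gamma)$, no second moment is lost, and \eqref{fast} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider a minimizing sequence for the data of Proposition \ref{upper}. By \eqref{three}, Lemma \ref{structure} applies for all large $n$. Pass to a subsequence such that, weakly in $L^2$,
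\[
v^n\rightharpoonup v^*=\bar v+D,\qquad\theta^n\rightharpoonup\theta^*,\qquad\theta^nv^n\rightharpoonup J,
\]
where $\theta^n=\theta(f^n)$. The fields $D$ and $J$ are divergence free. By \eqref{three} their third components vanish. Hence \emph{for almost every $z$ they are divergence free as fields on $M$}.

Let $Z$ be a continuous field on $M$ with $Z=\dot\gamma$ on $\gamma$, and put $R=Z-\bar v$. Lemma \ref{structure} gives $\int\theta^n=O(s)$ and $\int\theta^n|v^n-Z|^2=o(s)$. Together with \eqref{amb} this yields
\begin{equation}\label{form}
v^n-\bar v=\theta^nR+E^n,\qquad\|E^n\|^2=o(s)\quad\text{for large }n.
\end{equation}
In the limit, in $L^2$,
\[
D=\theta^*R+o(\sqrt s),\qquad J=\theta^*Z+o(\sqrt s),\qquad\|\theta^*\|^2\le\int\theta^*=O(s).
\]

\noindent{\bf First step.} We show that the fast fluid is dilute where it crosses the potential flow. Take a small disc $U$ in the interior of $M$, centered at a point of transversality of $\gamma$, on which $\det(Z,\bar v)$ is bounded away from zero. Determinants are computed in the coordinates $(x,y)$. Let $\phi\in C_c^\infty(U)$ be non-negative and equal to $1$ near the center.

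For almost every $z$ we can write $J=(S_y,-S_x)$ on $U$, where $S$ has mean zero. Then $\det(J,D)=D_1S_x+D_2S_y$. Since $D$ is divergence free on the slices,
\[
\int\phi\det(J,D)=-\int S\,(D_1\phi_x+D_2\phi_y).
\]
On each slice, the planar Sobolev inequality gives $\|S\|_{L^2(U)}\le C\|J\|_{L^1(U)}$. Let $N$ be a fixed neighborhood of $\gamma$ in $M$. By \eqref{fast}, the integral of $\theta^*$ over $(M\setminus N)\times\TT$ is $o(s)$. Splitting $U$ into $U\cap N$ and $U\setminus N$, and integrating in $z$, we obtain
\[
\|S\|_{L^2(U\times\TT)}\le C|N|^{1/2}\sqrt s+o(\sqrt s).
\]
As $|N|$ can be taken arbitrarily small, this norm is $o(\sqrt s)$. Since $\|D\|=O(\sqrt s)$, we get $\int\phi\det(J,D)=o(s)$. On the other hand, $\det(J,D)=-(\theta^*)^2\det(Z,\bar v)+o(s)$ in $L^1$. Therefore $\int\phi\,(\theta^*)^2=o(s)$, and
\begin{equation}\label{dilute}
\int\phi\,|D|^2=o(s).
\end{equation}

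\noindent{\bf Second step.} Let $d$ be the signed distance to $\gamma$ near the center of $U$. Let $\chi\ge0$ be a smooth cut-off, positive at the center and supported in a small neighborhood where $\phi=1$. Take
\[
\xi=\nabla(\chi d^2)\times\nabla z .
\]
On $\gamma$, the meridional gradient of $\xi$ is a non-vanishing multiple of $\chi\,\mathbf t\otimes\nu$, where $\mathbf t$ and $\nu$ are the unit tangent and normal. Thus $\Sigma_\xi(R,R)$ is a non-vanishing multiple of $\chi\,(R\cdot\mathbf t)(R\cdot\nu)$ there. We have $R\cdot\mathbf t=m-\bar v\cdot\mathbf t>0$, and $R\cdot\nu=-\bar v\cdot\nu\ne0$ on $\gamma\cap U$. Hence
\[
c_0:=\int_0^T\Sigma_\xi(R,R)(\gamma(t))\,dt\ne0 .
\]
Neither $\xi$ nor $c_0$ depends on $\epsilon$.

By \eqref{three}, $\int\Sigma_\xi(v^n,v^n)\to0$. Expanding $v^n=\bar v+(v^n-\bar v)$ and using weak convergence, we find
\[
\int\Sigma_\xi(v^*,v^*)=\int\Sigma_\xi(D,D)-\lim_{n\to\infty}\int\Sigma_\xi(v^n-\bar v,v^n-\bar v).
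\]
The first term on the right is $o(s)$ by \eqref{dilute}. In the second, insert $1=\theta^n+(1-\theta^n)$ and apply Lemma \ref{structure}. The result is
\begin{equation}\label{defect}
\int\Sigma_\xi(v^*,v^*)=-c_0s+o(s).
\end{equation}
This proves (a) once $\epsilon$ is fixed small enough.

\noindent{\bf Third step.} Suppose that a subsequence converges in measure; we may assume that it is the one above. In \eqref{form}, the terms $\bar v$ and $\theta^nR$ are uniformly bounded. Egorov's theorem then gives
\[
\limsup\|v^n-v^*\|^2\le C\limsup\|E^n\|^2=o(s).
\]
By \eqref{three},
\[
\int\Sigma_\xi(v^*,v^*)=-\lim\int\Sigma_\xi(v^n-v^*,v^n-v^*)=o(s),
\]
which contradicts \eqref{defect} for small $\epsilon$. Finally, a bounded sequence of divergence-free fields in $L^2$ whose curls are bounded in $L^1$ is relatively compact in $L^1_{loc}$. This completes the proof of (b).
\end{proof}

\section{Thin shells}\label{sec:thin}

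Parametrize $\Gamma$ by arc length $x\in\TT$, with inward normal $\nu$ and $\Gamma''=\kappa\nu$. At the point $\Gamma(x)+d\,\nu(x)$ define $y$ by
\[
\delta y=\int_0^d(1-\kappa(x)t)\,\rho(\Gamma(x)+t\nu(x))\,dt,
\]
and let $M=\{|y|\le\frac12\}$. The Euclidean volume element is $\delta\,dx\,dy\,dz$. We have $d=N(x,\delta y)$, where $N$ is smooth and $N(x,t)=t/\rho(\Gamma(x))+O(t^2)$. With $k=\kappa/\rho(\Gamma)$,
\begin{equation}\label{metric}
G_M=(1-\kappa N)^2dx^2+(N_x\,dx+\delta N_t\,dy)^2=(1-2\delta ky)\,dx^2+O(\delta^2).
\end{equation}
In this section $O(\cdot)$ and $o(\cdot)$ refer to $\delta\to0$. For the metric and for quantities built from $\psi$, they hold with all derivatives. Recall the data \eqref{thindata}, and put $f_0(y)=y+\eta y^2/2$, so that $f_0(\pm\frac12)=f_\pm$.

\begin{lem}\label{base}
We have $\psi=f_0+O(\delta)$. The field $u=\psi_y\partial_x-\psi_x\partial_y$ has no zeros, and solves the Euler equations with pressure $p=H(\psi)-\frac12|u|^2$.
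\end{lem}

\begin{proof}
Write the one-form dual to $u$ as $\beta=\beta_1dx+\beta_2dy$. The Euler--Lagrange equation for $\psi$, with its two boundary values, is
\[
L\psi:=\partial_y\beta_1-\partial_x\beta_2=\eta .
\]
It gives $i_ud\beta=-\eta\,d\psi=-dH(\psi)$, which is the Euler equation in Bernoulli form.

By \eqref{metric}, $L=\partial_y^2+\delta L_1$, where $L_1$ has uniformly smooth coefficients. Starting from $f_0$, define $f_{j+1}$ by $\partial_y^2f_{j+1}=-L_1f_j$ with zero boundary values. Each $f_j$ is uniformly smooth, and $L\sum_{j\le l}\delta^jf_j=\eta+O(\delta^{l+1})$. The ellipticity constant of $L$ is at least $c\delta^2$, so its Dirichlet inverse is bounded by a power of $1/\delta$ in each Sobolev space. Taking $l$ large gives $\psi=f_0+O(\delta)$. In particular $\psi_y>0$, so $(\psi,z)$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}(i)]
For $a\in[f_-,f_+]$, let $y=Y(x)$ be the stream line $\psi=a$. Define a closed one-form on $M$ by
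\[
\lambda_a=(\beta_1+Y'\beta_2)(x,Y)\,dx+d\big[\beta_2(x,Y)\,(y-Y)\big],
\]
and put
\[
Q_a=H(a)-p-\tfrac12|\lambda_a|^2 .
\]
On the stream line, $\lambda_a=\beta$ and so $Q_a=0$. Since $\lambda_a$ is closed, $\frac12d|\lambda_a|^2$ is its covariant derivative along its own dual field. On the stream line this equals $\nabla_u\beta=-dp$. Hence $dQ_a=0$ there as well.

We now compute $\partial_y^2Q_a$ on all of $M$. By \eqref{metric}, $\beta_2=O(\delta^2)$. The $dy$ component of $\lambda_a$ is therefore $O(\delta^2)$, and its $dx$ component is independent of $y$ up to $O(\delta^2)$. Using the orthonormal coframe in \eqref{metric}, we see that $|\lambda_a|^2$ is affine in $y$ up to $O(\delta^2)$. The $y$ component of the Euler equation reads
\[
-p_y=u\cdot\nabla\beta_2-\tfrac12(\partial_yG)(u,u)=\delta k\,\psi_y^2+O(\delta^2).
\]
Consequently
\[
\partial_y^2Q_a=2\delta\eta k\,(1+\eta y)+O(\delta^2)\ge c\,\delta\eta,
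\]
because $k>0$ and $\delta=o(\eta)$. It follows that $Q_a\ge c\,\delta\eta\,(\psi-a)^2$ on $M$.

For an admissible pair, evaluate $\lambda_a$ and $Q_a$ at $a=f$, and identify $\lambda_f$ with its dual field. Then, pointwise,
\[
\tfrac12|v|^2+H(f)=\tfrac12|v-\lambda_f|^2+Q_f+\lambda_f(v)+p .
\]
Write $\lambda_a=W(a)\,dx+d\phi_a$, with $\phi_a$ smooth in $(a,x,y)$. Since $v\cdot\nabla f=0$, we have $\lambda_f(v)=W(f)v_1+v\cdot\nabla(\phi_f)$. By \eqref{flux}, its integral is the same for all admissible pairs. For the pair $(\psi,z)$ the first two terms on the right vanish. Thus
\[
I(f,g)-I(\psi,z)=\int\Big\{\frac12|v-\lambda_f|^2+Q_f\Big\}.
\]
As $|\lambda_f-u|\le C|f-\psi|$, the inequality follows. The statements about (A) and (C) follow because these functionals equal $I+\mathcal D$ up to a constant, with $\mathcal D\ge0$ vanishing at the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}(ii)]
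For an admissible pair put
\[
b=f_0^{-1}(f)\in[-\tfrac12,\tfrac12],\qquad e=v_1-1-\eta b,\qquad\sigma(x)=\operatorname{sign}k(x).
\]
Then $2H(f)=(1+\eta b)^2$, and \eqref{flux} becomes
\begin{equation}\label{fluxb}
\iint F(b)\,v_1\,dy\,dz=\int_{-1/2}^{1/2}F(t)(1+\eta t)\,dt .
\end{equation}

\noindent{\bf First step.} We expand the functional. We have $v_1^2+2H(f)=e^2+2(1+\eta b)v_1$, and the integral of the last term is constant by \eqref{fluxb}. Since $\int ky=0$ and $\eta^2=\delta$,
\[
\int\big((1-\kappa N)^2-1\big)v_1^2=-4\delta\eta\int kyb+O(\delta^2+\delta\|e\|+\delta\|e\|^2).
\]
Next,
\[
-4kyb=2|k|(b-\sigma y)^2-2|k|(b^2+y^2),
\]
and \eqref{fluxb} gives $\int|k|b^2=\int|k|y^2+O(\eta+\|e\|)$. Hence there is a constant $I_\delta$, independent of the pair, such that
\begin{equation}\label{expand}
\begin{aligned}
2(I-I_\delta)={}&\|e\|^2+\|N_xv_1+\delta N_tv_2\|^2+\|\rho v_3\|^2+2\delta\eta\int|k|(b-\sigma y)^2\\
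&+O(\delta^2+\delta\|e\|+\delta\|e\|^2).
\end{aligned}
\end{equation}

\noindent{\bf Second step.} We show that $I_A\le I_\delta+o(\delta\eta)$. Fix $\epsilon>0$. Choose an area-preserving isotopy $\varphi_t$ of the cross-section such that $\varphi_1$ is within $\epsilon$ of $(y,z)\mapsto(-y,z)$ in $L^2$. Choose a smooth function $t\colon\TT\to[0,1]$ that, outside a set of measure $\epsilon$, equals $0$ where $k>0$ and $1$ where $k<0$. Let
\[
\Phi(x,y,z)=(x,\varphi_{t(x)}(y,z)).
\]
For the corresponding pair, Lemma \ref{base} gives $b\circ\Phi=y+O(\delta)$ and $v_1\circ\Phi=\psi_y$. Thus $e=O(\delta)$, $|v_2|\le C_\epsilon$ and $\int|k|(b-\sigma y)^2\le C\epsilon+O(\delta)$. By \eqref{drop} and \eqref{expand},
\[
I_A\le I_\delta+C\epsilon\,\delta\eta+C_\epsilon\delta^2 ,
\]
which proves the claim.

Now use \eqref{three} and \eqref{expand}, with $N_x=O(\delta)$ and $N_t\ge c>0$. Every minimizing sequence satisfies, for large $n$,
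\begin{equation}\label{bounds}
\|e^n\|=o(\delta^{3/4}),\qquad\|v_2^n\|=o(\delta^{-1/4}),\qquad\int|k|(b^n-\sigma y)^2=o(1).
\end{equation}

\noindent{\bf Third step.} Pass to a subsequence such that $v^n\rightharpoonup v^*$, $b^n\rightharpoonup b^*$ and $b^nv^n\rightharpoonup J$. The bounds \eqref{bounds} hold for $e^*=v_1^*-1-\eta b^*$, $v_2^*$ and $b^*$. Moreover
\[
\|v_1^*-1\|+\|J_1-b^*\|=O(\eta),\qquad\|J_2\|=o(\delta^{-1/4}).
\]
By \eqref{three}, $v_3^*=J_3=0$. So both fields are divergence free and tangent to the walls on almost every slice. The function
\[
S=\int_{-1/2}^y(v_1^*-1)\,dy'
\]
then satisfies $S_y=v_1^*-1$, $S_x=-v_2^*$ and $\|S\|=O(\eta)$. For a fixed smooth $\phi(x,y)$, test $\Div J=0$ with $\phi S$:
\[
\int\phi J_1v_2^*=\int\Big\{\phi J_2(v_1^*-1)+S(J_1\phi_x+J_2\phi_y)\Big\}=O(\eta\,\delta^{-1/4}).
\]
Replacing $J_1$ by $b^*$ costs an error of the same size. Hence
\begin{equation}\label{nocorr}
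\int\phi\,b^*v_2^*=o(1).
\end{equation}

\noindent{\bf Last step.} Since $k$ takes both signs, there is $\chi\in C^\infty(\TT)$ such that $\chi'$ is supported in $\{k\ne0\}$ and $\int\chi'\sigma\,dx=1$. Choose $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $\int\zeta'y\,dy=1$, and take the divergence-free field
\[
\xi=\chi(x)\zeta'(y)\,\partial_x-\chi'(x)\zeta(y)\,\partial_y .
\]
By \eqref{metric} and $v_3^*=0$,
\[
\int\Sigma_\xi(v^*,v^*)=\int\big\{\chi'\zeta'(v_1^*)^2+\chi\zeta''v_1^*v_2^*\big\}+O\big(\delta+\delta\|v_2^*\|+\delta^2\|v_2^*\|^2\big),
\]
and the error is $o(\eta)$. Subtract the identity $\int\{\chi'\zeta'v_1^*+\chi\zeta''v_2^*\}=0$, which follows from $\Div v^*=0$, and insert $v_1^*-1=\eta b^*+e^*$. This gives
\[
\int\Sigma_\xi(v^*,v^*)=\eta\int\chi'\zeta'b^*+\eta\int\chi\zeta''b^*v_2^*+O\big(\eta^2+\|e^*\|+\|e^*\|\,\|v_2^*\|\big)+o(\eta).
\]
By \eqref{bounds}, the first integral on the right is $1+o(1)$ and the $O$-term is $o(\delta^{1/2})=o(\eta)$. The second integral is $o(1)$ by \eqref{nocorr}. Therefore
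\[
\int\Sigma_\xi(v^*,v^*)=\eta\,(1+o(1))\ne0
\]
for small $\delta$, and $v^*$ is not a weak solution. Strong convergence is excluded by \eqref{three}.
\end{proof}

\begin{rem}
The proof of (ii) uses only \eqref{metric} and the invariance of the metric in $z$. It therefore applies, with $\rho=1$, to a thin channel $M\times\TT$ around any periodic plane graph $\Gamma$ that is not a straight line. It also applies if $(f,g)=(\psi,z)$ is prescribed on the section $x=0$, which is the type of boundary condition used in \cite{BW}. Indeed, the rescaling in Proposition \ref{general} preserves this condition, and the functions $t$ and $\chi$ can be chosen to vanish near $x=0$.
\end{rem}

\end{document}
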